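# The Grothendieck–Teichmüller group fixes every algebraic or analytic Poisson structure

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kontsevich's quantization of a Poisson structure requires a choice of formality morphism, and the Grothendieck–Teichmüller group permutes the choices. We prove that for algebraic, holomorphic, real-analytic and formal Poisson structures this action does not change the quantization, up to equivalence. In particular, every Kontsevich graph flow, including the tetrahedral flow, is a Poisson coboundary in these categories.

## 1. Introduction

### The problem and what was known

A symplectic manifold has a canonical DQ-algebroid. See Polesello–Schapira [PS], and Bressler–Rojas [BR], who follow Deligne's method. Poisson manifolds and varieties can also be quantized [K2, K3, Y1, Y3, VdB, CH], but the construction uses a formality morphism, for instance one obtained from a Drinfeld associator. Does the result depend on this choice?

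The possible choices are understood. A *graph cocycle* will mean a degree zero cocycle in Kontsevich's graph complex $\mathsf{GC}_2$. It is a series $\gamma=\sum_{n\ge4}\gamma_n$ of *homogeneous* cocycles, where $\gamma_n$ is a combination of connected graphs with $n$ vertices, $2n-2$ edges, and all valences at least three. Willwacher [Wi] proved that $H^0(\mathsf{GC}_2)=\mathfrak{grt}_1$.

A graph cocycle exponentiates to an $L_\infty$-automorphism $e^\gamma$ of polyvector fields. A formality morphism is *stable* if it is given by graphs, uniformly in the dimension. Dolgushev [D1, D2] proved that, given one stable formality morphism $\mathcal U$, every other is homotopic to some $\mathcal U\circ e^\gamma$. Homotopic morphisms give equivalent star products.

Infinitesimally, $\gamma$ moves a Poisson structure $\pi$ along Kontsevich's flow [K1]
$$Q_\gamma(\pi)=\sum_n\tfrac1{n!}\gamma_n(\pi,\dots,\pi).$$
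The question whether this Poisson cocycle can be nontrivial goes back to [K1]. It is raised in [DRW, Introduction], posed in [Ki, §7], and listed as open in [JK]. Triviality was known in special cases, notably:

* in dimension two, for the cocycles of the 3-, 5- and 7-wheels [K1, Bo, BLK];
* for the tetrahedron acting on Nambu brackets in dimensions three [BLK] and four [JSK].

Duflo observed an analogous triviality for the Duflo isomorphism; see [DRW]. On the other hand, the tetrahedral flow has no primitive given by graphs uniformly in the dimension [K1, Ki], and $\mathfrak{grt}_1$ does act nontrivially on $H^\bullet(X,\Lambda T_X)$ for some varieties $X$ [DRW].

### Results

A *space* is a smooth variety over a field $k$ of characteristic zero, a complex manifold, or a real-analytic manifold. A *coordinate domain* is affine space $\mathbb A^d_k$, the formal disc over $k$, a Stein open subset of $\mathbb C^d$, or an open subset of $\mathbb R^d$ with its real-analytic functions. Tensors belong to the corresponding category. We impose no condition on the singularities of $\pi$.

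**Theorem A.** *Let $\gamma$ be a homogeneous graph cocycle and $\pi$ a Poisson structure.*

1. *On a coordinate domain, $Q_\gamma(\pi)=[\pi,W]$ for some vector field $W$.*
2. *On any space $X$, the class defined by $\gamma$ in $\mathbb H^2(X,(\Lambda T_X,[\pi,\cdot]))$ vanishes.*

**Theorem B.** *Let $\pi=\hbar\pi_1+\hbar^2\pi_2+\cdots$ be a formal Poisson structure and $\gamma$ any graph cocycle.*

1. *On a coordinate domain, $e^\gamma\cdot\pi$ is gauge equivalent to $\pi$. Hence all stable formality morphisms assign equivalent star products to $\pi$.*
2. *On any space, a globalizable stable formality morphism $\mathcal U$, such as Kontsevich's, and its twist $\mathcal U\circ e^\gamma$ assign equivalent DQ-algebroids to $\pi$.*

The globalization meant in these statements is the standard one, recalled in §6.

**Theorem C.** *Let $d\ge2$, and let $P$ be the Nambu bracket*
$$\{f,g\}=\rho\,\det\frac{\partial(f,g,a_1,\dots,a_{d-2})}{\partial(z_1,\dots,z_d)}.$$
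*For every homogeneous graph cocycle $\gamma$ there is a vector field $W$, whose coefficients are differential polynomials in $\rho,a_1,\dots,a_{d-2}$, such that $Q_\gamma(P)=[P,W]$ identically.*

Theorem C applies to $C^\infty$ data, and thus to every smooth Poisson structure on $\mathbb R^2$. We do not settle the case of arbitrary $C^\infty$ Poisson structures in higher dimension.

### Method

Graph flows vanish in Darboux coordinates, so they have a canonical trivialization at the generic point. We show that it extends across the singular locus. Divisors are handled by logarithmic Darboux coordinates. The remaining obstruction lives in codimension two. If it were nonzero, it would survive an infinite sequence of blow-ups, and a Newton polygon argument excludes this.

Section 2 uses Gelfand–Kazhdan–Fedosov formal geometry, as in [DRW, Jo], and Yekutieli's averaging [Y2]. We also use ideas from Weinstein's splitting theorem [We], Polishchuk's Poisson blow-ups [Po], and Seidenberg's reduction of plane vector fields [Se].

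## 2. Charts and transgression

Until §6, fix a homogeneous graph cocycle $\gamma$ with $n$ vertices. Its operation places polyvector fields at the vertices and sums over the orientations of the edges. Each edge uses one index of its source to differentiate its target. We need three facts.

* **(G1)** If $M$ is a Maurer–Cartan element in polyvector fields with coefficients in a commutative dg algebra, then $\gamma(M):=\gamma(M,\dots,M)/n!$ is closed for $d+[M,\cdot]$.
* **(G2)** The operation is equivariant under linear changes of coordinates.
* **(G3)** The operation vanishes if some argument is a constant bivector or a vector field with affine coefficients.

The first is the cocycle condition [K1, Wi], and the second is clear. The third holds because all valences are at least three.

### Charts

A *framed ring* $(R,L)$ is a commutative $k$-algebra $R$ with a Lie algebroid $L$ that has a finite $R$-basis of commuting elements. We call such a basis a *frame* and its dual a *coframe*. Thus coframes are the bases of $\Omega=L^*$ consisting of closed forms. The action of $L$ on $R$ need not be faithful. A morphism of framed rings is a ring map $R\to R'$ with a compatible identification $L'=R'\otimes_RL$.

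Let $D=(D_i)$ be a frame with coframe $(\omega^i)$. Write $\widehat{\mathrm{Sym}}\,\Omega=R[[u]]$, where $u^i$ corresponds to $\omega^i$. The Taylor map
$$\tau_D(f)=\exp\Big(\sum u^iD_i\Big)f,\qquad \tau_D(D_i)=\partial_{u^i}$$
identifies $\Lambda L$, with its Schouten bracket, with the formal polyvector fields in $u$ that are flat for $\nabla_D=d-\sum\omega^i\partial_{u^i}$.

Let $\mathcal G$ be the group of $R$-linear substitutions $u^i\mapsto u^i+O(u^2)$. A *chart* is a map $\varphi=g\tau_D$ with $g\in\mathcal G$. It determines $g$.

This notion does not depend on the frame. If $D'_j=\sum a^i_jD_i$ is another frame, let $g^i$ be the series without constant term satisfying $\partial g^i/\partial u'^j=\tau_{D'}(a^i_j)$. The substitution $g:u^i\mapsto g^i$ lies in $\mathcal G$. The chain rule gives $\tau_{D'}=g\tau_D$ and $\nabla_{D'}=g\nabla_Dg^{-1}$.

We will compare different subrings and lattices inside one framed field. A chart is *defined over* a framed subring if, for a frame $D$ of that subring, it equals $g\tau_D$ with all coefficients of $g$ in the subring.

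**Example 1.** Write $\omega$ for the remaining members of a coframe. The Taylor charts of $(dx,\omega)$ and $(dx/x,\omega)$ differ by $u\mapsto\log(1+u)$, where $u$ corresponds to $dx/x$. So the first chart is defined over both the ordinary and the logarithmic lattice.

Likewise, the Taylor charts of $(dx,dy,\omega)$, $(dx,d(y/x),\omega)$ and $(d(x/y),dy,\omega)$ are all defined over the lattice with coframe $(dx/x,dy/y,\omega)$.

Fix a Poisson element $\pi\in\Lambda^2L$. A chart $\psi$ is *Darboux* if $\psi(\pi)$ is independent of $u$.

To treat parameters, suppose that a coframe contains forms $dz_i$ with $\iota_{dz_i}\pi=0$. Put $L_0=\bigcap\ker dz_i$. A chart is *fibred* if $g$ fixes the variables $u^i$ corresponding to these forms.

**Proposition 2.** *There are alternating functions of charts*
$$B(\varphi_0)\in\Lambda^2L,\qquad V(\varphi_0,\varphi_1)\in L,\qquad F(\varphi_0,\varphi_1,\varphi_2)\in R,$$
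*natural for morphisms of framed rings, with the following properties.*

*(a) We have $[\pi,B]=0$ and*
$$
\begin{aligned}
{}[\pi,V(\varphi_0,\varphi_1)]&=B(\varphi_1)-B(\varphi_0),\\
[\pi,F(\varphi_0,\varphi_1,\varphi_2)]&=V(\varphi_1,\varphi_2)-V(\varphi_0,\varphi_2)+V(\varphi_0,\varphi_1),\\
0&=\textstyle\sum_{i=0}^3(-1)^iF(\varphi_0,\dots,\widehat{\varphi_i},\dots,\varphi_3).
\end{aligned}
$$

*(b) $B(\tau_D)=Q_\gamma(\pi)$, computed using the derivations $D_i$.*

*(c) Each of $B,V,F$ vanishes when all its arguments are Darboux.*

*(d) $B,V,F$ are homogeneous in $\pi$ of degrees $n,n-1,n-2$, for scalars killed by $L$.*

*(e) On fibred charts, $B,V,F$ lie in $\Lambda L_0$. They equal the corresponding functions for $(R,L_0)$, with the charts restricted by setting the parameter variables $u^i$ to zero.*

*Proof.* Let $\varphi_i=g_i\tau_D$ for $0\le i\le r$, and let $t$ range over the simplex $\Delta^r$. There is a unique $g_t\in\mathcal G(R[t])$ with
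$$\sum_i t_i\log(g_ig_t^{-1})=0.$$
Indeed, replacing $g_t$ by $e^vg_t$ changes the left side by $-v$ plus terms of higher order in $u$. So the equation can be solved uniquely, order by order.

The average $\varphi_t=g_t\tau_D$ is compatible with faces and permutations. If all $\varphi_i$ are Darboux, start the recursion at $g_0$. Every correction $v$ then preserves the common constant bivector $\varphi_i(\pi)$, so $\varphi_t$ is Darboux. In the same way, an average of fibred charts is fibred.

Put $P=\varphi_t(\pi)$, and write
$$g_t(\nabla_D+d_t)g_t^{-1}=d+d_t+[A,\cdot],$$
where $A$ is a one-form with values in formal vector fields. Then $P+A$ is a Maurer–Cartan element of
$$\mathcal F=(\Lambda\Omega\otimes\Omega^\bullet(\Delta^r)\otimes\Lambda L)[[u]].$$
By (G1), $c=\gamma(P+A)$ is a cocycle of total degree two for $\mathbb D=d+d_t+[P+A,\cdot]$. A change of frame changes $A$ by a form with values in linear vector fields. By (G2) and (G3), $c$ is independent of the frame.

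Write $\mathbb D=-\delta+\epsilon$, where $\delta=\sum\omega^i\partial_{u^i}$. The standard Koszul homotopy contracts $(\mathcal F,\delta)$ onto $\Omega^\bullet(\Delta^r)\otimes\Lambda L$. This homotopy raises the sum of the $u$-degree and the polyvector degree, and $\epsilon$ does not lower that sum. So the homological perturbation lemma applies.

The perturbed inclusion is the usual Fedosov lift to flat sections, namely $\varphi_t$. The transferred differential is therefore $d_t+[\pi,\cdot]$. We obtain a chain map
$$p:(\mathcal F,\mathbb D)\to(\Omega^\bullet(\Delta^r)\otimes\Lambda L,\ d_t+[\pi,\cdot]),\qquad p\varphi_t=\mathrm{id}.$$
It is natural, independent of the frame, and compatible with faces and permutations.

Define $B,V,F$ as $\pm\int_{\Delta^r}p(c)$ for $r=0,1,2$. With suitable signs, Stokes' formula gives (a).

For the chart $\tau_D$ the form $A$ is constant in $u$, so $c=\tau_D(Q_\gamma(\pi))$. This proves (b).

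Since $c$ has total degree two, each of its terms contains at most two copies of $A$. As $n\ge4$, it contains a copy of $P$. Hence (G3) gives (c).

The component of $c$ of polyvector degree $j$ has degree $n-2+j$ in $\pi$. Each occurrence of $[P,\cdot]$ in $p$ raises both degrees by one. This proves (d).

In the fibred case, the components of $A$ in the parameter directions are constant, so they do not contribute to $c$. Thus $c$ and $p(c)$ involve only $\Lambda L_0$. On such elements every operation above commutes with setting $dz_i$ and the corresponding $u^i$ to zero. This proves (e). ∎

By naturality, **if $\pi$ and the charts are defined over a framed subring, then so are $B,V,F$.** We use this constantly.

## 3. Darboux charts

Let $I_j$ be the ideal generated by the coefficients of $\pi^j\in\Lambda^{2j}L$. Over a local framed domain $(O,L)$, call $\pi$ *tame* if $\pi\in\Lambda^2L$ and every $I_j$ is principal and stable under $L$. Over a field, every Poisson element is tame.

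**Lemma 3.** *A tame Poisson element has a Darboux chart over $(O,L)$. In the presence of parameters, the chart can be chosen fibred.*

*Proof.* Write $I_j=(a_j)$. Stability gives $\tau_D(a_j)=a_j\cdot(\text{unit})$. So $P=\tau_D(\pi)$ is a Poisson structure on $O[[u]]$ for which each $I_j(P)$ is generated by an element of $O$. We show, by induction on the number of variables, that any such $P$ is constant in suitable coordinates vanishing at $u=0$.

If $P\neq0$, write $P=a_1P'$. Then $P'$ is Poisson and has a unit coefficient $\{u^i,u^j\}'$, which we call the pivot. Put $p=u^i$ and $\xi=\{p,\cdot\}'$. Solve $\xi(q)=1$ with $q\in(u^j)$, recursively in powers of $u^j$. Then $q$ is $u^j$ times a unit.

The field $\eta=\{\cdot,q\}'$ commutes with $\xi$. For $l\ne i,j$, put
$$w^l=\sum_{a,b\ge0}\frac{(-q)^a(-p)^b}{a!\,b!}\,\xi^a\eta^b(u^l).\tag{1}$$
These series are killed by $\xi$ and $\eta$, and $(p,q,w)$ is a coordinate system. The Jacobi identity gives
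$$P'=\partial_p\wedge\partial_q+P''(w).$$
For each $m$, the ideal $I_m(P'')$ generates $I_{m+1}(P')$, so it is generated by $a_{m+1}/a_1^{m+1}\in O$. Apply the induction hypothesis to $P''$.

Finally, let $g$ send each resulting coordinate to its linear part. Then $g\in\mathcal G$, and $g\tau_D$ is Darboux. Parameter variables never occur in a pivot and are unchanged by (1). ∎

This construction inverts only finitely many elements. Hence for any framed domain $R$ there is $b\ne0$ such that

$(*)$ a Darboux chart is defined over $R[1/b]$, and every nonzero $I_j$ is the unit ideal there.

A *divisorial ring* is a framed discrete valuation ring $(O,L)$ whose uniformizer $x$ satisfies $dx\notin x\Omega$. It has a coframe $(dx,\omega)$. Let $L^{\log}\subset L$ consist of the elements preserving $(x)$. This lattice has coframe $(dx/x,\omega)$.

An ideal is *Poisson* if it is stable under $\iota_\alpha\pi$ for all $\alpha\in\Omega$. Thus $(x)$ is Poisson exactly when $\pi\in\Lambda^2L^{\log}$.

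**Lemma 4.** *Over a divisorial ring, a Poisson element $\pi\in\Lambda^2L$ is tame for at least one of $L$ and $L^{\log}$. If it is tame for both, some Darboux chart is defined over both.*

*Proof.* Every ideal of $O$ is principal and stable under $L^{\log}$. So if $(x)$ is Poisson, $\pi$ is tame for $L^{\log}$.

Otherwise some member $\alpha$ of a coframe gives an element $\xi=\iota_\alpha\pi$ with $\xi(x)$ a unit. Since $\alpha$ is closed, $[\xi,\pi]=0$, so $\xi$ preserves every $I_j$. This forces $I_j=0$ or $I_j=O$. Hence $\pi$ is tame for $L$.

Suppose that $\pi$ is tame for both lattices. Run the proof of Lemma 3 for $L$, with $u^1$ corresponding to $dx$. The ideal $J=(x,u^1)$ is Poisson for $P$, and the nonzero $a_j$ are units. So $u^1$ does not occur in the pivot, and (1) gives $J=(x,w^1)$. The same holds at each inductive step. The resulting $g$ therefore preserves $J$.

In the logarithmic coordinates $(u^1/x,u^2,\dots)$, the condition $g(u^1)\in(x,u^1)$ says that $g$ has coefficients in $O$. By Example 1, $g\tau_D$ is defined over both lattices. ∎

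## 4. The generic trivialization and its extension across divisors

Work over a framed field $K$ with a Poisson element $\pi$. A *marking* of a chart $\varphi$ is a $K$-valued function $f$ on the set of Darboux charts such that
$$f(\psi)-f(\psi')=F(\psi,\psi',\varphi).$$
By Lemma 3 and Proposition 2(a),(c), the markings of $\varphi$ form a torsor under $K$. They extend uniquely along extensions of framed fields.

For marked charts $m=(\varphi,f)$ and $m'=(\varphi',f')$, define
$$W(m)=V(\psi,\varphi)+[\pi,f(\psi)],\qquad G(m,m')=F(\psi,\varphi,\varphi')+f(\psi)-f'(\psi).$$
Proposition 2(a),(c) shows that these are independent of the Darboux chart $\psi$, and that
$$
\begin{aligned}
{}[\pi,W(m)]&=B(\varphi),\\
[\pi,G(m,m')]&=V(\varphi,\varphi')+W(m)-W(m'),\\
G(m,m')+G(m',m'')-G(m,m'')&=F(\varphi,\varphi',\varphi'').
\end{aligned}\tag{2}
$$
If $\varphi$ is fibred, we may take $\psi$ fibred. Proposition 2(e) then gives
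$$W(m)\in L_0.\tag{3}$$

Now let $(O,L)$ be a divisorial ring with fraction field $K$, and let $\pi\in\Lambda^2L$. Call a Darboux chart *adapted* if it is defined over one of the lattices $L,L^{\log}$ for which $\pi$ is tame.

A *reference* is a marked chart $m_0=(\varphi_0,f_0)$ such that $\varphi_0$ is defined over both lattices and $f_0(\psi)\in O$ for an adapted $\psi$. References exist by Example 1 and Lemmas 3 and 4.

The condition does not depend on the adapted chart. If $\psi,\psi'$ are defined over the same lattice, then $F(\psi,\psi',\varphi_0)\in O$. Otherwise, pass through the common Darboux chart of Lemma 4. It follows that references satisfy
$$W(m_0)\in L,\qquad G(m_0,m_0')\in O.$$

**Definition.** A marked chart $m=(\varphi,f)$, with $\varphi$ defined over $(O,L)$, is *regular at $O$* if $G(m,m_0)\in O$ for a reference $m_0$.

By (2), this does not depend on $m_0$. The definitions and (2) give the following properties, for charts defined over $(O,L)$.

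* **(R1)** The regular markings of a chart form a torsor under $O$.
* **(R2)** If $m$ is regular, then $m'$ is regular if and only if $G(m,m')\in O$.
* **(R3)** If $m$ is regular, then $W(m)\in L$.
* **(R4)** If $\pi$ is tame for $L$ and $\psi$ is Darboux over $(O,L)$, then $(\varphi,f)$ is regular if and only if $f(\psi)\in O$.
* **(R5)** Regularity is preserved by local extensions $O\subset O'$ of divisorial rings.

For (R5), note that $x$ remains a uniformizer, because $dx$ is nonzero modulo the maximal ideal of $O'$. Hence a reference remains a reference.

Call a framed ring $R$ *admissible* if it is a regular Noetherian domain and, at each prime of height one or two, the differentials of a regular system of parameters are independent over the residue field. A marking of a chart over $R$ is *regular* if it is regular at every prime of height one.

Call $R$, with its Poisson element, *good* if some chart over $R$ has a regular marking. By (R2), every chart over $R$ then has one. Otherwise call $R$ *bad*.

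**Lemma 5.**

1. *A flat injective morphism of admissible rings preserves regular markings.*
2. *An admissible ring is good if all its localizations at primes of height two are good. In particular, admissible rings of dimension at most one are good.*

*Proof.* (1) A prime of height one contracts to a prime of height one or zero. Use (R5) in the first case. In the second case the local ring contains the original fraction field, and (R4) applies.

(2) Fix a chart over $R$, take a Darboux chart $\psi$ as in $(*)$, and let $f$ be the marking with $f(\psi)=0$. For each prime $\mathfrak p$ of height one there is a unique $a_{\mathfrak p}\in K/R_{\mathfrak p}$ such that $f+a_{\mathfrak p}$ is regular at $\mathfrak p$. By (R4), almost all $a_{\mathfrak p}$ vanish.

The Cousin complex of a regular ring is exact [Sh]. In particular,
$$K\to\bigoplus_{\operatorname{ht}\mathfrak p=1}K/R_{\mathfrak p}\to\bigoplus_{\operatorname{ht}\mathfrak q=2}H^2_{\mathfrak q}(R_{\mathfrak q})$$
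is exact. Since each $R_{\mathfrak q}$ is good, $(a_{\mathfrak p})$ maps to zero. So it comes from some $a\in K$, and $f+a$ is regular. ∎

## 5. Vanishing of the obstruction in codimension two

**Theorem 6.** *Every admissible ring with a Poisson element is good.*

By Lemma 5 it suffices to treat a two-dimensional admissible local ring $(S,\mathfrak m)$. Choose parameters $x,y$ and a coframe $(dx,dy,\omega)$, with frame $(\partial_x,\partial_y,D_3,\dots)$.

By Lemma 5(2), a chart over $S$ has regular markings $f_x$ over $S[1/x]$ and $f_y$ over $S[1/y]$. By (R1), $S$ is good exactly when the class
$$o=[f_x-f_y]\in H:=S[1/xy]\big/\big(S[1/x]+S[1/y]\big)$$
vanishes.

In the completion of $S$, the common kernel of $\partial_x$ and $\partial_y$ is a coefficient field. The $D_l$ preserve it and extend uniquely to its algebraic closure $\kappa$. The map $S\to\kappa[[x,y]]$ is flat and induces an injection on $H$. Its target is admissible, because an irreducible series cannot divide both its partial derivatives.

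By Lemma 5(1), this extension preserves badness. So from now on
$$S=\kappa[[x,y]],\qquad \kappa\text{ algebraically closed}.$$
We keep $\kappa$ and the forms $\omega$ fixed. Since $d\kappa$ lies in the span of $\omega$, the $D_l$ act coefficientwise for any choice of parameters $x,y$.

### Three lemmas

**Lemma 7.** *If $S$ is bad, then $\mathfrak m$ is Poisson and $\{x,y\}\in\mathfrak m^2$.*

*Proof.* By (R3), $[\pi,f_x-f_y]\in L[1/x]+L[1/y]$. So every $\xi=\iota_\alpha\pi$ kills the nonzero class $o$.

The space $H$ has the $\kappa$-basis $x^{-i}y^{-j}$, with $i,j\ge1$. Filter it by $i+j$. The associated graded space is a free module of rank one over $\kappa[\partial_x,\partial_y]$.

Let $a,b$ be the constant terms of $\xi(x),\xi(y)$. The leading part of $\xi$ on $H$ is $a\partial_x+b\partial_y$, which is injective unless $a=b=0$. Hence $\mathfrak m$ is Poisson.

Now write $\{x,y\}\equiv ax+by \pmod{\mathfrak m^2}$. Since $\mathfrak m$ is Poisson, $\{\cdot,y\}$ lies in $\mathfrak mL$. It acts on $\operatorname{gr}H$ as $(ax+by)\partial_x$. This operator is triangular with diagonal entries $-ia$, so it is injective unless $a=0$. By symmetry $b=0$. ∎

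**Lemma 8.** *If $S$ is bad, then $\pi$ is regular on the blow-up of $\mathfrak m$, the exceptional curve is Poisson, and the local ring at some closed point of that curve is bad.*

*Proof.* The blow-up is covered by the spectra of the admissible rings $R_1=S[y/x]$ and $R_2=S[x/y]$. Their coframes are $(dx,d(y/x),\omega)$ and $(d(x/y),dy,\omega)$. These define the same lattice on the overlap $R_{12}=S[y/x,x/y]$. Away from the exceptional curve $E$, they define the original lattice.

By Lemma 7, the elements
$$\pi(dx/x,\omega^l),\qquad \pi(d(y/x),\omega^l),\qquad \pi(dx/x,d(y/x))=\{x,y\}/x^2$$
lie in $R_1$. The symmetric statement holds for $R_2$. So $\pi$ is regular, and logarithmic along $E$.

Suppose that all closed points of $E$ are good. Let $\varphi_0,\varphi_1,\varphi_2$ be the Taylor charts of $S,R_1,R_2$. By Lemma 5(2), there are regular marked charts $m_i=(\varphi_i,f_i)$ over $R_i$ for $i=1,2$.

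Let $h_i$ be the marking of $\varphi_0$ with $G((\varphi_0,h_i),m_i)=0$. By (R2), $h_1$ is regular over $S[1/x]$ and $h_2$ is regular over $S[1/y]$. By (2),
$$h_1-h_2=G(m_1,m_2)-F(\varphi_0,\varphi_1,\varphi_2).$$

The first term lies in $R_{12}$ by (R2). The second lies in $S[1/xy]$. It also has no pole along $E$, because $\pi$ and all three charts are defined over the logarithmic lattice at $E$, by Example 1. Hence
$$h_1-h_2\in R_{12}=R_1+R_2\subset S[1/x]+S[1/y].$$
Thus $o=0$, a contradiction. ∎

For a reduced divisor $E\subset\{xy=0\}$, let $L_E\subset L$ be the lattice of elements tangent to $E$. Its coframe is obtained by replacing $dx$ with $dx/x$ if $\{x=0\}\subset E$, and likewise for $y$.

Call $\sigma\in\Lambda L_E$ *monomial* if it is a monomial in the equations of the branches of $E$, times an element that is nonzero modulo $\mathfrak m$.

**Lemma 9.** *If $\pi\in\Lambda^2L_E$ and every nonzero $\pi^j$ is monomial, then $S$ is good.*

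*Proof.* The element $\pi$ is tame for $(S,L_E)$, so it has a Darboux chart $\psi$ over this lattice. The Taylor chart of $(dx,dy,\omega)$ is defined over both $L$ and $L_E$. Mark it by $f(\psi)=0$. This marked chart is a reference at each branch of $E$. It is regular at all other primes of height one by (R4). ∎

### Proof of Theorem 6

Suppose that $S$ is bad. Applying Lemma 8 repeatedly, and completing each time, gives an infinite sequence of bad rings
$$S=S_0\to S_1\to S_2\to\cdots.$$
For $i\ge1$, let $E_i$ be the total exceptional divisor in $S_i$. Call $S_i$ *free* if $E_i$ has one branch, and a *corner* if it has two. Every branch is Poisson, so $\pi\in\Lambda^2L_{E_i}$. We show that Lemma 9 applies to some $S_i$, which is a contradiction.

For a nonzero $\sigma=\pi^j$, we use expansions
$$\sigma=\sum\sigma_{ab}\,x^ay^b,\qquad \sigma_{ab}\in\Lambda_\kappa(x\partial_x,\,y\partial_y,\,D_3,\dots).\tag{4}$$
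The monomial substitutions $(x,y)\mapsto(x,y/x)$ and $(x,y)\mapsto(x/y,y)$ do not change the $\kappa$-span of this frame.

**Case 1: all but finitely many $S_i$ are corners.**

From some point on, every step is one of these two substitutions, and the frame in (4) is a basis of $L_{E_i}$. The support of (4) has finitely many minimal monomials.

Any two monomials eventually become comparable under divisibility. Indeed, if their ratio is $x^a/y^b$ with $a,b>0$, a step replaces $(a,b)$ by $(a-b,b)$ or $(a,b-a)$. Both entries cannot stay positive forever.

So eventually one monomial in the support divides all the others, and $\sigma$ is monomial from then on. This holds simultaneously for the finitely many nonzero $\pi^j$.

**Case 2: all but finitely many $S_i$ are free.**

Fix a large $i$, with $E_i=\{x=0\}$. Each later step keeps $x$ and replaces $y$ by $y/x-\lambda$ for some $\lambda\in\kappa$. After subtracting a series in $x$ from $y$, we have $S_{i+r}=\kappa[[x,y/x^r]]$ for all $r$.

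For $\alpha=dx$ or $\alpha=\omega^l$,
$$\pi(\alpha,d(y/x^r))=x^{-r}\big(\pi(\alpha,dy)-r\,y\,\pi(\alpha,dx/x)\big)\in S_{i+r}.$$
So $\pi(\alpha,dy)|_{y=0}$ is divisible by every power of $x$, and therefore vanishes. Thus $\{y=0\}$ is Poisson. Add this curve and its strict transforms to the divisors. The argument of Case 1 now applies.

**Case 3: free points and corners both occur infinitely often.**

Consider a free point, with $E=\{x=0\}$. Write $\sigma=x^c\sigma_0$, where $\sigma_0\in\Lambda L_E$ is not divisible by $x$. Let $\nu\ge0$ be the order of $\sigma_0|_{x=0}$ at $y=0$. Then $\sigma$ is monomial exactly when $\nu=0$.

Put $\mu=\nu-1$ if the leading coefficient of $\sigma_0|_{x=0}$ has nonzero contraction with $dy$. Otherwise put $\mu=\nu$. Both numbers are independent of the coordinates, because the image of $dy$ in $L_E^*\otimes\kappa$ is well defined up to a nonzero scalar.

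Substituting $\partial_y=y^{-1}(y\partial_y)$ shows that the expansion (4) has these properties:

* all its terms have $a\ge c$ and $b\ge-1$;
* each $\sigma_{a,-1}$ is divisible by $y\partial_y$ in the exterior algebra;
* $\mu$ is the least $b$ with $\sigma_{cb}\ne0$.

Consequently, for any positive weights $p,q$, the terms minimizing $pa+qb$ satisfy
$$-1\le b\le\mu.\tag{5}$$

Let $\mu',\nu'$ be the invariants at the next free point in the sequence.

*Suppose that no corner intervenes.* Choose $y$ so that the new parameters are $x$ and $y'=y/x$. Then $\sigma=\sum\sigma_{ab}x^{a+b}y'^b$, and (5) gives $\mu'\le\mu$.

*Suppose that corners intervene.* The last exceptional curve corresponds to a monomial valuation with coprime weights $v(x)=p>v(y)=q\ge1$. On this curve, the new free point is given by $w=w_0\in\kappa^\times$, where $w=y^p/x^q$. The frame in (4) is a basis of the logarithmic lattice at that point.

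The terms of least weight in (4) form a monomial times a nonzero vector-valued polynomial $\Sigma(w)$. By (5), we can take $\deg\Sigma\le(\mu+1)/p$. Hence
$$\mu'\le\nu'=\operatorname{ord}_{w_0}\Sigma\le(\mu+1)/2.$$
There are three possibilities.

* If $\mu\ge2$, then $\mu'<\mu$.
* If $\mu\le0$, then $\nu'=0$ and $\mu'\le0$.
* If $\mu=1$, then $\mu'\le0$. This is clear when $\nu'=0$. When $\nu'=1$, we must have $p=2$ and $\Sigma=\sigma_{a,-1}(1-w/w_0)$ for some $a$. The element $\sigma_{a,-1}\ne0$ is divisible by $y\partial_y$, and $y\partial_y(w-w_0)=2w$ is a unit. So its contraction with $d(w-w_0)$ is nonzero, and $\mu'=\nu'-1=0$.

After finitely many passages through corners, every nonzero $\pi^j$ therefore has $\mu\le0$, and this persists. After one more passage they all have $\nu=0$, so Lemma 9 applies.

Each case gives a contradiction. This proves Theorem 6. ∎

## 6. Proofs of the main theorems

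### Admissible rings

We use the Jacobian criterion in the following form [Ma, Theorems 30.6 and 30.8]. Let $R\supset k$ be a regular Noetherian domain whose maximal ideals have height $d$ and residue fields algebraic over $k$. Suppose that there are $z_1,\dots,z_d\in R$ and $k$-derivations $\partial_1,\dots,\partial_d$ with $\partial_iz_j=\delta_{ij}$. Then the Jacobian matrix of every prime $\mathfrak p$ has rank $\operatorname{ht}\mathfrak p$ modulo $\mathfrak p$.

So the following rings are admissible:

* the ring of a connected smooth affine variety with étale coordinates;
* $k[[z_1,\dots,z_d]]$;
* the ring of analytic germs along a closed complex polydisc or a closed real cube, which is Noetherian by Frisch's theorem [Fr];
* $R[[\hbar]]$ for any of these rings $R$, with $\partial_\hbar$ added to the frame.

Restriction to a smaller coordinate patch is injective. It is also flat, since it induces isomorphisms of completed local rings at the maximal ideals of the target.

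### Globalization

We recall the construction by simplicial families of formal charts [Y1, Y3]; compare [VdB, DRW, CH].

Cover $X$ by coordinate patches $U_a$, which are affine opens or interiors of closed polydiscs or cubes. Let $\varphi_a$ be their Taylor charts. On each $U_{a_0\dots a_r}\times\Delta^r$, form the complex $\mathcal F$ and the form $A$ from the proof of Proposition 2.

Families of sections compatible with faces form a dg Lie algebra $\mathfrak g$, with differential $d+d_t+[A,\cdot]$. It is a model for $R\Gamma(X,\Lambda T_X[1])$. A Poisson structure $\pi$ gives the Maurer–Cartan element $P$.

A stable formality morphism is *globalizable* if its higher components vanish when all arguments are vector fields, or when one argument is a linear vector field. Applying it in the variables $u$ and twisting by $A$ maps $\mathfrak g$ to the analogous model for polydifferential operators. Gauge classes of formal Maurer–Cartan elements there give equivalence classes of DQ-algebroids.

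The same procedure turns $e^{s\gamma}$ into a one-parameter group $\Phi_s$ of $L_\infty$-automorphisms of $\mathfrak g$. It is compatible with composition, because $e^{s\gamma}$ fixes $A$. The velocity of $\Phi_s$ at $P$ is $c=\gamma(P+A)$.

The map $p$, followed by integration over simplices, is a quasi-isomorphism from $\mathfrak g$ twisted by $P$ to the Čech complex of $(\Lambda T_X,[\pi,\cdot])$, up to shift. With our signs, it sends $c$ to
$$\big(B(\varphi_a),\ V(\varphi_a,\varphi_b),\ F(\varphi_a,\varphi_b,\varphi_c)\big).\tag{6}$$
This cocycle represents the class in Theorem A(2).

### Proof of Theorem A

By Theorem 6, each $\varphi_a$ extends to a regular marked chart $m_a$. By (R3) and normality, $W_a=W(m_a)$ is a vector field on $U_a$ without poles.

On any coordinate patch inside $U_a\cap U_b$, both marked charts remain regular by Lemma 5(1). By (R2), $G(m_a,m_b)$ has no poles there. By naturality, these functions glue to a function $G_{ab}$ on $U_a\cap U_b$.

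Equations (2) say that (6) is the coboundary of $(W_a,G_{ab})$. This proves part (2).

On a coordinate domain, take every $\varphi_a$ to be the standard Taylor chart. Then the terms $V$ and $F$ in (6) vanish, and $(G_{ab})$ is a Čech cocycle of functions. Since $H^1(\mathcal O)=0$, we can change the markings by regular functions so that all $G_{ab}$ vanish. The $W_a$ then glue to a vector field $W$. By Proposition 2(b), $[\pi,W]=Q_\gamma(\pi)$. ∎

### Proof of Theorem B

Write $\pi=\hbar\pi'$. For each homogeneous component $\gamma_n$, repeat the preceding proof for $\pi'$ over the rings $R[[\hbar]]$, treating $\hbar$ as a parameter.

By (3), the resulting $W_a$ have no $\partial_\hbar$ component. By Proposition 2(e), $(W_a,G_{ab})$ is a primitive of the $\hbar$-linear cocycle (6) for $\pi'$. By Proposition 2(d),
$$(\hbar^{n-1}W_a,\ \hbar^{n-2}G_{ab})$$
is a primitive of the cocycle for $\pi$.

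The sum of these primitives over $n\ge4$ converges $\hbar$-adically and is divisible by $\hbar$. The comparison with the Čech complex is $\hbar$-linear and is a quasi-isomorphism modulo $\hbar$. Therefore
$$c=d_Pw\qquad\text{for some }w\in\hbar\,\mathfrak g^0[[\hbar]],$$
where $d_P$ denotes the differential twisted by $P$.

Put $P_s=(\Phi_s)_*P$. Let $T_s$ be the tangent map of $\Phi_s$ at $P$. It is a chain map from $d_P$ to $d_{P_s}$. The group law gives
$$\frac{dP_s}{ds}=T_s(c)=d_{P_s}(T_sw).$$
Modulo any power of $\hbar$, both $P_s$ and $T_sw$ are polynomial in $s$. Indeed, each copy of $P$ contributes a factor $\hbar$, and at most two copies of $A$ occur in these degrees.

Integrating $T_sw$ in the pro-nilpotent gauge group shows that $P_1$ is gauge equivalent to $P_0=P$. Since $L_\infty$-morphisms preserve gauge equivalence, part (2) follows.

On a coordinate domain, the proof of Theorem A(1) gives $Q_\gamma(\pi)=[\pi,w]$ for a global formal vector field $w$ divisible by $\hbar$. The same integration, now in global polyvector fields, shows that $e^\gamma\cdot\pi$ is gauge equivalent to $\pi$. Dolgushev's theorem, recalled in §1, gives the assertion about star products. ∎

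### Proof of Theorem C

Let $\mathbf B$ be the affine space of tuples $(\rho,a_1,\dots,a_{d-2})$ of polynomials of degree at most $N$. Put $R=k[\mathbf B\times\mathbb A^d]$. It carries the tautological Nambu bracket $\pi$, for which the coordinates of $\mathbf B$ are parameters. Let $\tau$ be the standard Taylor chart of $\mathbf B\times\mathbb A^d$.

Translations of $\mathbb A^d$ act on $\mathbf B\times\mathbb A^d$ by affine maps, preserving $\pi$ and $\tau$. Their ring of invariants $J$ is the polynomial ring in the derivatives of order at most $N$ of $\rho,a_1,\dots,a_{d-2}$, evaluated at $z$. We have $R=J[z]$.

These derivatives, together with $z$, form a coordinate system whose frame is translation invariant. It makes $J$ an admissible framed ring, on which the frame vectors in the $z$ directions act by zero. Both $\pi$ and $\tau$ are invariant, so they are defined over $J$.

Theorem 6 and (R3) now give a translation-invariant polynomial vector field $W$ with $[\pi,W]=Q_\gamma(\pi)$. By (3), applied over the fraction field of $R$, it is tangent to $\mathbb A^d$. Its components $W(z_i)\in J$ are differential polynomials. Thus $Q_\gamma(P)=[P,W]$ holds modulo derivatives of order greater than $N$.

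Grade differential polynomials by the total number of derivatives. Then $P$ has weight $d-2$ and $Q_\gamma(P)$ has weight $nd-2$. Keep only the component of $W$ for which $[P,W]$ has weight $nd-2$. If $N\ge nd-2$, no derivative of order greater than $N$ occurs in this weight. So the identity holds exactly. ∎
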